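\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}

\newcommand{\HH}{{\mathbb H}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\db}{\bar\partial}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\sech}{sech}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{conjecture}[thm]{Conjecture}

\begin{document}

\title{Prescribing Dirac eigenvalues on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the Dirac spectrum of a closed spin surface of genus $\gamma$ can be prescribed in any interval $(0,L)$ to consist of $m$ arbitrary simple eigenvalues if and only if $2m\le\gamma-\alpha$, where $\alpha$ is the parity of the spin structure. We also bound the multiplicity of the $k$-th positive eigenvalue by $2k+\gamma$ for every metric, and prove that this bound has the right order in both $k$ and $\gamma$.
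\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and statement of results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The eigenvalues of the Dirac operator $D$ on a closed spin manifold move with the Riemannian metric, and one would like to know how far the topology restricts them. In dimensions at least three Dahl \cite{dahl} proved that the non-zero spectrum in an interval $(-L,L)$ can be made equal to any finite set of simple eigenvalues, subject only to the symmetry forced by the dimension. He conjectured that multiplicities can be prescribed as well. Nowaczyk \cite{nowaczyk} later found multiple eigenvalues in dimensions $0,6,7$ modulo $8$.

This paper treats dimension two. Let $M$ be a closed connected spin surface of genus $\gamma$. The spectrum of $D$ is symmetric and the eigenspaces are quaternionic vector spaces. As in \cite{dahl}, multiplicities are counted over $\HH$. We write
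$$
0<\lambda_1\le\lambda_2\le\cdots
$$
for the positive eigenvalues and put $h=\dim_\HH\ker D$. The zero eigenvalue is well understood. The parity $\alpha\in\{0,1\}$ of $h$ depends only on the spin structure \cite{atiyah}, and $h\le(\gamma+1)/2$ \cite{hitchin}. For the other eigenvalues there are two basic questions.

\begin{question}\label{q1}
How many Dirac eigenvalues can be prescribed on a given surface?
\end{question}

\begin{question}\label{q2}
Is the multiplicity of $\lambda_k$ bounded in terms of $k$ and $\gamma$? If so, how large can it be?
\end{question}

The closest earlier result on Question \ref{q2} known to us is due to Ferus, Leschke, Pedit and Pinkall \cite{flpp}. Their Pl\"ucker formula bounds the multiplicity of $\lambda$ in terms of the genus and of $\lambda^2\operatorname{area}(M)$. The latter quantity is unbounded even for $\lambda=\lambda_1$ \cite{ammann_jammes}. Recent work on surfaces concerns its minimum in a conformal class \cite{kmp,martynyuk} and comparison theorems under curvature assumptions \cite{qsw}.

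Our first theorem answers Question \ref{q1} exactly for simple eigenvalues, and up to a constant factor when multiplicities are allowed.

\begin{thm}\label{main1}
Let $M$ be a closed connected spin surface of genus $\gamma$ and parity $\alpha$, and let $m\ge1$.
\begin{itemize}
\item
Suppose that $2m\le\gamma-\alpha$. For any $0<l_1<\dots<l_m<L$ there is a metric on $M$ with $h=\alpha$ whose Dirac eigenvalues in $(0,L)$, listed with multiplicity, are $l_1,\dots,l_m$.
\item
Suppose that $2m>\gamma-\alpha$. There is a constant $C=C(\gamma,m)$ such that
$$
\lambda_{m+1}\le C\lambda_m
$$
for every metric on $M$. Thus no list $l_1,\dots,l_m$ is the spectrum in $(0,L)$ once $L>Cl_m$.
\item
Suppose that $9m\le\gamma-\alpha$. Then the first statement holds for all $0<l_1\le\dots\le l_m<L$.
\end{itemize}
\end{thm}

The second theorem answers Question \ref{q2}.

\begin{thm}\label{main2}
Let $M$ be a closed connected spin surface of genus $\gamma$, and let $k\ge1$.
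\begin{itemize}
\item
If the conformal structure of a metric admits a meromorphic function of degree $d\ge1$, then $\lambda_k$ has multiplicity at most $d+h+2(k-1)$.
\item
Every conformal class on $M$ contains a metric for which $\lambda_k$ has multiplicity $k$.
\item
The maximal multiplicity $\overline m_k(M)$ of $\lambda_k$ over all metrics satisfies
$$
\frac{k+\gamma}{20}\le\overline m_k(M)\le 2k+\gamma .
$$
\end{itemize}
\end{thm}

On the sphere this gives $k\le\overline m_k(S^2)\le2k-1$. In particular the first Dirac eigenvalue of every metric on $S^2$ is simple. The constants $9$ and $20$ are not meant to be optimal.

The multiplicity bound comes from multiplying eigenspinors by a meromorphic function, in the spirit of the trial functions of \cite{ppw,yang_yau}. The quaternionic structure forces half of these products to have Rayleigh quotient at most that of the eigenspinor. The bound on $\lambda_{m+1}/\lambda_m$ combines the Deligne--Mumford compactness theorem with an estimate for the singular values of the Cauchy transform. The constructions start from two explicit models with a multiple eigenvalue, one on the sphere and one on a hyperelliptic surface. These are carried over to $M$ by a degree argument, as in \cite{cdv88,dahl}.

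For the Laplace operator on functions, Cheng \cite{cheng}, Besson \cite{besson} and Nadirashvili \cite{nadirashvili} bounded multiplicities on surfaces by means of nodal domains, a tool which is not available for spinors. See \cite{berard_helffer,clz} for recent work. Colin de Verdi\`ere \cite{cdv87} showed that any finite number of simple Laplace eigenvalues can be prescribed on every closed surface. By Theorem \ref{main1} the corresponding statement for the Dirac operator fails on every closed surface. The threshold in that theorem is closer in nature to the bound of Otal and Rosas \cite{otal_rosas} on the number of small eigenvalues of a hyperbolic surface.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use the complex description of spinors \cite{atiyah,hitchin}. A spin structure on a Riemann surface is a holomorphic square root $S$ of the canonical bundle. Two spin structures of the same parity on $M$ differ by an orientation-preserving diffeomorphism, see \cite{johnson}. In a holomorphic coordinate we write sections of $S$ as $s\sqrt{dz}$ and metrics as $f^2|dz|^2$, and we call $f|dz|$ the \emph{weight} of the metric. With $\db=\partial/\partial\bar z$ and Lebesgue measure $dA$, the expressions
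$$
\langle s,t\rangle=\int s\bar t\,f\,dA,\qquad
Ts=f^{-1}\,\overline{2\db s},\qquad
\Omega(s,t)=\langle t,Ts\rangle=\int t\,2\db s\,dA
$$
do not depend on the coordinate. The bilinear form $\Omega$ is skew.

The bundle $S$ is one of the half-spinor bundles. The anti-linear operator $T$ is the composition of $D$ with the quaternionic structure, and $D^2=-T^2$ on $S$. Let $\sigma_1\le\sigma_2\le\cdots$ be the square roots of the eigenvalues of $-T^2$, repeated according to complex multiplicity. They are given by the min-max principle for $\|Ts\|/\|s\|$ on the Sobolev space $H^1$, and
\begin{equation}\label{sigma}
\sigma_1=\dots=\sigma_h=0,\qquad \sigma_{h+2k-1}=\sigma_{h+2k}=\lambda_k .
\end{equation}
The kernel of $T$ is the space $H^0(S)$ of holomorphic sections. On a finite sum of eigenspaces the $\sigma_j$ are the singular values of the matrix of $\Omega$ in an orthonormal basis. Multiplying the weight by a constant divides all $\sigma_j$ by that constant.

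In the plane, $2\db$ is inverted by the Cauchy transform
$$
\cC\nu(z)=\frac1{2\pi}\int\frac{\nu(w)}{z-w}\,dA(w).
$$
It is bounded from $L^{4/3}$ to $L^4$. Hence, for $f\ge0$ in $L^2$, the operator $f^{1/2}\cC f^{1/2}$ on $L^2$ is compact and depends continuously in norm on $f$. It is skew-symmetric. To any skew-symmetric matrix or integral operator $B$ we associate the self-adjoint operator
$$
\widehat B=\begin{pmatrix}0&B\\B^*&0\end{pmatrix},
$$
which commutes with the quaternionic structure $\mathbf j(u,v)=(\bar v,-\bar u)$. Its positive eigenvalues are the non-zero singular values of $B$, and their quaternionic multiplicities are half the complex multiplicities of these singular values.

The next lemma is a form of the stability argument of Arnold and Colin de Verdi\`ere \cite{cdv88}.

\begin{lemma}\label{stable}
Let $A(x)$, for $x$ near $0\in\RR^p$, be a smooth family of compact self-adjoint operators on a quaternionic Hilbert space $\mathcal H$. Let $a_1,\dots,a_r$ be distinct non-zero eigenvalues of $A(0)$, with eigenspaces $E_i$ and orthogonal projections $P_i$. Assume that every tuple of self-adjoint $\HH$-linear endomorphisms of $E_1,\dots,E_r$ has the form $(P_i\,dA_0(x)P_i)_i$.

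Let $A_n(x)$ be continuous families of self-adjoint operators on quaternionic Hilbert spaces $\mathcal H\oplus\mathcal H_n$ such that $\|A_n(x)-A(x)\oplus0\|\to0$ uniformly in $x$. Then for large $n$ there are $x_n\to0$ such that each $a_i$ is an eigenvalue of $A_n(x_n)$ of multiplicity $\dim E_i$.
\end{lemma}

\begin{proof}
Restrict $x$ to a subspace on which $x\mapsto(P_i\,dA_0(x)P_i)_i$ is bijective. For $A$ near $A(0)\oplus0$ let $Q_i(A)$ be the spectral projection for a small interval around $a_i$, and put $F_i(A)=P_i(A-a_i)Q_i(A)P_i$. Since $Q_i(A)$ maps $E_i$ isomorphically onto its range, $F_i(A)=0$ exactly when $A=a_i$ on that range. The resolvent formula for $Q_i$ shows that $F_i$ is Lipschitz and that $F_i(A(x))=P_i\,dA_0(x)P_i+O(|x|^2)$. So $x\mapsto(F_i(A(x)))_i$ has degree $\pm1$ on every small ball. On each such ball the same holds for $x\mapsto(F_i(A_n(x)))_i$ when $n$ is large, and this map then has a zero in the ball.
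\end{proof}

We also need a surgery theorem. That surgery creates no new small eigenvalues is familiar from \cite{baer_dahl,adh}. We need in addition the first order term of the eigenvalues which come from the kernel. Expansions of this kind are classical in the theory of theta functions \cite{fay}.

Let $X$ be a closed spin Riemann surface, not necessarily connected, and let $V=H^0(X,S)$. Choose finitely many pairs of points $(x_e,y_e)$, surrounded by disjoint closed unit coordinate discs with coordinates $z,w$ and frames $\sqrt{dz},\sqrt{dw}$. For small $\tau_e\in\CC\setminus\{0\}$ remove the discs $|z|\le|\tau_e|^2$, $|w|\le|\tau_e|^2$ and identify the remaining annuli by
$$
zw=-\tau_e^2,\qquad \sqrt{dw}=\tau_ez^{-1}\sqrt{dz},\qquad \sqrt{dz}=-\tau_ew^{-1}\sqrt{dw}.
$$
We let $\tau_e=c_e\tau+o(\tau)$ as $\tau\searrow0$, call $c_e\in\CC$ the \emph{strength} of the neck, and denote the resulting spin surface by $X_\tau$. Strength zero is allowed. On $V$ define
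$$
\omega(s,t)=\sum_ec_e\big(s(x_e)t(y_e)-s(y_e)t(x_e)\big).
$$

\begin{thm}\label{surgery}
Let $f$ range over a compact family of smooth weights on $X$, and let $(s_a)$ be an orthonormal basis of $V$ for the weight $f$, depending continuously on $f$. For small $\tau$ there are weights $f_\tau$ on $X_\tau$ with the following properties, uniformly in $f$.
\begin{itemize}
\item $\sigma_{\dim V+1}\ge c$ for a constant $c>0$ independent of $\tau$.
\item The span of the first $\dim V$ eigensections has an orthonormal basis, continuous in $f$, in which $\Omega$ has the matrix $2\pi\tau\big(\omega(s_a,s_b)+o(1)\big)$.
\end{itemize}
\end{thm}

\begin{proof}
Fix a cut-off function $\chi\ge0$ with compact support in the open unit disc and $\chi=1$ for $|z|\le1/2$. For $s\in V$ put
$$
f_\tau=\chi(w)f(z)|dz|+\chi(z)f(w)|dw|,\qquad
\tilde s=\chi(w)s(z)\sqrt{dz}+\chi(z)s(w)\sqrt{dw}
$$
on each neck, and $f_\tau=f$, $\tilde s=s$ elsewhere. On the half-neck $|z|\ge|\tau_e|$ the $z$-coefficients of $f_\tau$ and $\tilde s$ are bounded and converge pointwise to those of $f$ and $s$. The same holds on the other half. Therefore $\langle\tilde s,\tilde t\rangle\to\langle s,t\rangle$.

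The derivative $\db\tilde s$ is supported where $1/2\le|z|\le1$ or $1/2\le|w|\le1$. On the first annulus it equals $\tau_es(y_e)z^{-1}\db\chi+O(\tau^3)$, and on the second it equals $-\tau_es(x_e)w^{-1}\db\chi+O(\tau^3)$. Since $\int t\,z^{-1}\db\chi\,dA=-\pi t(0)$ for holomorphic $t$, we get
\begin{equation}\label{quasi}
\|T\tilde s\|=O(\tau),\qquad \Omega(\tilde s,\tilde t)=2\pi\tau\,\omega(s,t)+o(\tau).
\end{equation}

Next let $u_\tau$ be sections with $\|u_\tau\|=1$ and $\|Tu_\tau\|\to0$, for a convergent sequence of weights $f$. Apply the planar inequality $\|v\|_{L^4}\le C\|\db v\|_{L^{4/3}}$ to $v=\chi(z)\chi(w)u_\tau$. Both norms are conformally invariant and the area is bounded, so $u_\tau$ is bounded in $L^4$ on the necks. By H\"older's inequality no $L^2$-mass concentrates in a part of a neck of small area. A subsequence therefore converges without loss of mass to an $L^2$ holomorphic section on $X$ minus the points $x_e,y_e$, that is, to an element of $V$. Orthonormal families converge to orthonormal families, and the first claim follows.

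Let $\Pi$ be the projection onto the first $\dim V$ eigensections. It commutes with $T$. By \eqref{quasi} and the first claim, $(1-\Pi)\tilde s$ and $T(1-\Pi)\tilde s$ are $O(\tau)$. Hence $\Omega(\Pi\tilde s,\Pi\tilde t)=\Omega(\tilde s,\tilde t)+O(\tau^2)$. Orthonormalizing the $\Pi\tilde s_a$ gives the required basis.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Multiple eigenvalues on the sphere}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we construct a degenerate weight on $S^2=\CC\cup\{\infty\}$ whose $k$-th eigenvalue has multiplicity $k$, and then move it to an arbitrary surface.

\begin{prop}\label{sphere}
For every $k\ge1$ there is a bounded function $f\ge0$ with compact support in $\CC$ such that $B=f^{1/2}\cC f^{1/2}$ has the following properties.
\begin{itemize}
\item $\widehat B$ has exactly $k-1$ eigenvalues larger than $1$, and $1$ is an eigenvalue of multiplicity $k$.
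\item For $\phi$ in a suitable finite-dimensional subspace of $C_c^\infty(\CC,\RR)$, the family $e^\phi\widehat Be^\phi$ satisfies the assumption of Lemma \ref{stable} at the eigenvalue $1$.
\end{itemize}
\end{prop}

The weight is rotationally symmetric, so the Dirac equation reduces to the Zakharov--Shabat system, as for the soliton spheres of Taimanov \cite{taimanov}. We use one soliton followed by a thin shell. That shells of a critical strength have exceptional spectral behaviour is known for other Dirac operators, see \cite{bhop}.

\begin{proof}
Write $z=e^{x+iy}$ and $f=U(x)/|z|$, where $U\ge0$ is bounded, non-zero and has compact support. The eigenvectors of $\widehat B$ with eigenvalue $1/\lambda$ are the pairs $f^{1/2}(a,b)$, where $2\db a=\lambda fb$, $-2\partial b=\lambda fa$, and $a,b$ vanish at infinity. Separate variables by
$$
(z^{1/2}a,\bar z^{1/2}b)=e^{i\kappa y}(p(x),-q(x)),\qquad \kappa\in\ZZ+\tfrac12 .
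$$
Then $(p,q)$ must decay at both ends and solve
\begin{equation}\label{zs}
p'=\kappa p-\lambda Uq,\qquad q'=-\kappa q+\lambda Up .
\end{equation}
Since $\mathbf j$ exchanges $\kappa$ and $-\kappa$, we consider only $\kappa>0$. The solution which decays on the left may be taken real. Its polar angle $\theta_\kappa$ vanishes to the left of the support of $U$ and satisfies
\begin{equation}\label{angle}
\theta_\kappa'=\lambda U-\kappa\sin2\theta_\kappa .
\end{equation}
Let $\Theta_\kappa(\lambda U)$ be its value at the right end of the support. It increases strictly with $\lambda$, starting from $0$. The mode $\kappa$ contributes one quaternionic dimension to the eigenspace exactly when $\Theta_\kappa(\lambda U)\in\pi/2+\pi\ZZ$.

Put $N=k-1$ and $\kappa_*=N+1/2$. We will find $U$ with
\begin{equation}\label{goal}
\Theta_\kappa(U)=3\pi/2\quad\text{for }0<\kappa<N,\qquad \Theta_{\kappa_*}(U)=\pi/2 .
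\end{equation}
This implies the first claim. Indeed, solutions of \eqref{angle} cannot cross a multiple of $\pi/2$ downwards, so $0\le\theta_{\kappa_*}\le\pi/2$. Comparison then gives $\Theta_\kappa(U)<\pi/2$ for $\kappa>\kappa_*$. Thus $\lambda=1$ has multiplicity $N+1$, and each of the $N$ modes $\kappa<N$ contributes one smaller $\lambda$.

From now on $\lambda=1$. For the soliton $U_0=2N\sech(2Nx)$ the system \eqref{zs} has the solutions
\begin{align*}
\psi_\kappa&=e^{\kappa x}\big(\kappa-N\tanh 2Nx,\ N\sech2Nx\big),\\
\psi^*_\kappa&=e^{-\kappa x}\big(N\sech2Nx,\ \kappa+N\tanh2Nx\big),
\end{align*}
with Wronskian $\kappa^2-N^2\ne0$. The angle of $\psi_\kappa$ starts from $0$ at $-\infty$. At $+\infty$ it tends to $\pi$ if $\kappa<N$ and to $0$ if $\kappa>N$.

Add to $U_0$ a small function $v$ supported in $[0,1]$. The solution equal to $\psi_\kappa$ for $x\le0$ is then a positive multiple of $\psi_\kappa+\beta_\kappa(v)\psi_\kappa^*$ for $x\ge1$. Differentiating its Wronskian with $\psi_\kappa$ gives
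$$
\beta_\kappa(v)=\frac1{\kappa^2-N^2}\int v\,|\psi_\kappa|^2\,dx+O(\|v\|_\infty^2).
$$
The analytic functions $|\psi_\kappa|^2$ have different growth rates, so they are linearly independent on $[0,1]$. We may thus restrict $v$ to an $N$-dimensional space on which the $\beta_\kappa$ with $\kappa<N$ are coordinates near $0$. For large $\ell$ and $t$ in a fixed ball of $\RR^N$, choose $v$ so that $\beta_\kappa=t_\kappa e^{-2(N-\kappa)\ell}$. Then $v\to0$ as $\ell\to\infty$, so $U_0+v\ge0$ for large $\ell$. The explicit solutions give, uniformly in $t$,
$$
e^{2N\ell}\big(\theta_\kappa(\ell)-\pi\big)\to\frac{2N+(\kappa+N)t_\kappa}{\kappa-N}\quad(\kappa<N),
\qquad e^{2N\ell}\theta_{\kappa_*}(\ell)\to4N .
$$
We take the ball large and then fix a large $\ell$. The map
\begin{equation}\label{degree}
(t,\mu)\mapsto\Big(\big(\theta_\kappa(\ell)-\theta_{\kappa_*}(\ell)-\pi\big)_{\kappa<N},\ \theta_{\kappa_*}(\ell)+\mu-\pi/2\Big)
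\end{equation}
then has degree $\pm1$ about the origin on the product of the ball with $[\pi/4,3\pi/4]$.

Now define $U$ to be a constant $u>0$ on $[-R-1,-R]$, to be $U_0+v$ on $(-R,\ell)$, to be $\mu/\delta$ on $[\ell,\ell+\delta]$, and to vanish elsewhere. Let $R\to\infty$ and $u,\delta\to0$. The change on the left alters the angles at $-R$ by $o(1)$. Up to a fixed point $x_0$ the angles lie in $[0,\pi/4]$, where \eqref{angle} does not increase the distance between solutions. So the angles at $x_0$, and hence at $\ell$, change by $o(1)$. The last interval adds $\mu+o(1)$ to each angle. Thus
$$
(t,\mu)\mapsto\big((\Theta_\kappa(U)-\Theta_{\kappa_*}(U)-\pi)_{\kappa<N},\ \Theta_{\kappa_*}(U)-\pi/2\big)
$$
converges uniformly to \eqref{degree} and eventually has a zero. This proves \eqref{goal}.

We may choose $u<1/2$ so that the numbers $\xi_\kappa=\sqrt{\kappa^2-u^2}$, $0<\kappa\le\kappa_*$, are rationally independent. This excludes only countably many $u$, because the functions $u\mapsto\xi_\kappa$ have different branch points.

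For the second claim let $\Psi_\kappa=e^{i\kappa y}(p_\kappa,-q_\kappa)$ be the $k$ solutions just found. The derivative of $e^\phi\widehat Be^\phi$, as a form on the eigenspace, is $2\int\phi\,U\langle\Psi,\Psi'\rangle\,dx\,dy$. So it suffices to prove that the functions $|\Psi_\kappa|^2$, together with the real and imaginary parts of
\begin{align*}
\langle\Psi_\kappa,\Psi_{\kappa'}\rangle&=e^{i(\kappa-\kappa')y}(p_\kappa p_{\kappa'}+q_\kappa q_{\kappa'}),\\
\langle\Psi_\kappa,\mathbf j\Psi_{\kappa'}\rangle&=e^{i(\kappa+\kappa')y}(q_\kappa p_{\kappa'}-p_\kappa q_{\kappa'})
\end{align*}
for $\kappa<\kappa'$, are linearly independent for $x\in[-R-1,-R]$. There $(p_\kappa,q_\kappa)$ is a combination of
$$
e^{\xi_\kappa x}(\cos\vartheta_\kappa,\sin\vartheta_\kappa)\quad\text{and}\quad e^{-\xi_\kappa x}(\sin\vartheta_\kappa,\cos\vartheta_\kappa),
$$
where $\sin2\vartheta_\kappa=u/\kappa$ and $0<\vartheta_\kappa<\pi/4$. The first coefficient is non-zero since $q_\kappa(-R-1)=0$. The exponential $e^{(\xi_\kappa+\xi_{\kappa'})x}$ occurs only in the functions belonging to the pair $\kappa\le\kappa'$. Its coefficients there are non-zero multiples of $\cos(\vartheta_\kappa-\vartheta_{\kappa'})$ and, for $\kappa<\kappa'$, of $\sin(\vartheta_\kappa-\vartheta_{\kappa'})$, and these do not vanish. Since the frequencies $\kappa'-\kappa$ and $\kappa'+\kappa$ differ, independence follows.
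\end{proof}

\begin{prop}\label{transplant}
Every conformal class on a closed connected spin surface contains a metric for which $\lambda_k$ has multiplicity $k$.
\end{prop}

\begin{proof}
Fix a weight $f_0$ in the class and a coordinate disc. Let $G$ be the generalized inverse of $2\db$ with respect to $f_0$. It is skew-symmetric, it is bounded from $L^{4/3}$ to $L^4$, and in the disc it differs from $\cC$ by a smooth kernel. For any weight $F$ in the class, the numbers $1/\sigma_{h+j}$ are the non-zero singular values of
$$
B_F=(1-Q)F^{1/2}GF^{1/2}(1-\overline Q),
$$
where $Q$ is the orthogonal projection of $L^2$ onto $F^{1/2}H^0(S)$. Indeed $B_F$ is the generalized inverse of $F^{-1/2}\,2\db\,F^{-1/2}$.

Let $f$ and $\phi$ be as in Proposition \ref{sphere}, with $\phi$ near $0$. Choose smooth $f_r\ge0$, supported in a fixed disc $\Delta\subset\CC$, with $f_r\to f$ in $L^2$ as $r\to0$. Put
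$$
F=r^{-1}(e^{2\phi}f_r)(z/r)\,|dz|+r^{1/2}f_0 .
$$
The first summand is bounded in $L^2$ and has integral $O(r)$. The second tends to $0$ in $L^2$. Identify $L^2(r\Delta)$ with $L^2(\Delta)$ by dilation. Then $F^{1/2}GF^{1/2}$ differs from $e^\phi Be^\phi\oplus0$ by $o(1)$ in norm, the smooth part of $G$ contributing $O(r)$. For $s\in H^0(S)$ the proportion of $\int F|s|^2\,dA$ which comes from $r\Delta$ is $O(r^{1/2})$. Hence the factors $1-Q$ and $1-\overline Q$ also contribute $o(1)$.

All this is uniform in $\phi$. Lemma \ref{stable} gives $r$ and $\phi$ such that $\widehat B_F$ has the eigenvalue $1$ with multiplicity $k$ and exactly $k-1$ larger eigenvalues.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Prescribing eigenvalues in higher genus}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now use Theorem \ref{surgery} to turn harmonic spinors into prescribed eigenvalues. Put $b(1)=2$ and $b(m)=9m$ for $m\ge2$.

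\begin{prop}\label{prescribe}
Let $0<l_1<\dots<l_r<L$ and let $m_1,\dots,m_r$ be positive integers with $\sum b(m_i)\le\gamma-\alpha$. Then $M$ has a metric with $h=\alpha$ whose eigenvalues in $(0,L)$ are the $l_i$, with multiplicities $m_i$.
\end{prop}

The construction has three building blocks.
\begin{itemize}
\item An odd torus. Here $H^0(S)$ is spanned by a section without zeros.
\item An even torus. Here $H^0(S)=0$.
\item A hyperelliptic surface $z\colon Y_n\to\CC\cup\{\infty\}$ of genus $2n-1$, with $S=z^*\mathcal O(n-1)$. Here $H^0(S)$ has a basis $e_a=z^ae_0$, $0\le a<n$, where $e_0$ vanishes only over $\infty$, see \cite{baer_schmutz}.
\end{itemize}

\begin{lemma}\label{moments}
Let $H$ be the inner product on $H^0(Y_n,S)$ for which the $e_a$ are orthogonal and
$$
H(e_a,e_a)=\sin^{-2}(\pi t_a),\qquad t_a=(a+\tfrac12)/n .
$$
Every inner product near $H$ is induced by a smooth weight on $Y_n$, which can be chosen to depend continuously on the inner product.
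\end{lemma}

\begin{proof}
The functions $z^a\bar z^b$ are linearly independent. So the linear map from smooth real weights of arbitrary sign to Hermitian forms is onto, and the image of the positive weights is an open convex cone. It suffices to show that $H$ lies in this cone. Otherwise a separating functional gives a non-zero Hermitian matrix $(x_{ab})$ with $\sum x_{ab}z^a\bar z^b\ge0$ on $\CC$ and $\sum x_{ab}H(e_a,e_b)\le0$. Substitute $v=|z|^{2n}$ in
$$
\frac{\pi^2}{\sin^2\pi t}=\int_0^\infty\frac{v^{t-1}\log v}{v-1}\,dv,\qquad 0<t<1 .
$$
This shows that $H(e_a,e_b)=\int z^a\bar z^b\,d\rho$ for a rotation-invariant measure $\rho$ with positive density. Hence $\sum x_{ab}H(e_a,e_b)>0$, a contradiction.
\end{proof}

If $\omega$ is non-degenerate we regard $\omega^{-1}$ as an element of $V\otimes V$.

\begin{lemma}\label{block}
Let $n=2m$. One can join $Y_n$ and $n$ odd tori by necks so that the result is connected of genus at most $9m$, the form $\omega$ is non-degenerate, and the component of $\omega^{-1}$ in $H^0(Y_n,S)^{\otimes2}$ is a positive multiple of a unitary matrix in an $H$-orthonormal basis.
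\end{lemma}

\begin{proof}
Put $\eta_a=e^{2\pi it_a}$, so that $\eta_{n-1-a}=\eta_a^{-1}$. For $0\le j<n$ choose a point $y_j\in Y_n$ over $e^{2\pi ij/n}$, and a frame there in which $e_a(y_j)=\eta_a^j$ for all $a$. Evaluation at the $y_j$ is an isomorphism onto $\CC^n$. If $(\epsilon_j)$ is the dual basis, then $e_a=\sum_j\eta_a^j\epsilon_j$. Define
$$
g_a=\eta_a^m(2-\eta_a-\eta_a^{-1})=4i(-1)^a\sin^2\pi t_a,\qquad
W_{jl}=\frac1n\sum_{a=0}^{n-1}g_a\eta_a^{j-l}.
$$
The matrix $W$ is skew since $g_{n-1-a}=-g_a$. Moreover $W_{jl}=0$ unless $j-l$ is congruent to $m$ or $m\pm1$ modulo $n$. So at most $3m$ entries above the diagonal are non-zero.

Join $y_j$ to the $j$-th torus, and join the tori $j<l$ whenever $W_{jl}\ne0$. The genus is at most $(2n-1)+n+3m<9m$. In the basis consisting of the $\epsilon_j$ and one section on each torus, we can choose the strengths so that
$$
\omega=\begin{pmatrix}0&I\\-I&W\end{pmatrix},\qquad
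\omega^{-1}=\begin{pmatrix}W&-I\\I&0\end{pmatrix}.
$$
The component in question is
$$
\sum_{j,l}W_{jl}\,\epsilon_j\otimes\epsilon_l=\frac1n\sum_ag_a\,e_a\otimes e_{n-1-a}.
$$
Since $|g_a|\,\|e_a\|_H\|e_{n-1-a}\|_H=4$ for every $a$, its matrix is $4/n$ times a unitary matrix.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prescribe}]
For each $i$ with $m_i=1$ take two odd tori joined by a neck of strength $1$. Choose their weights so that the matrix $B_i$ of $\omega^{-1}$ in an orthonormal basis has both singular values equal to $1/l_i$. Multiplying the weights by $e^{2x}$, $x\in\RR$, gives a family $B_i(x)=e^{2x}B_i$.

For each $i$ with $m_i\ge2$ take the configuration of Lemma \ref{block}. Give its tori the weights $\delta f_0$, with $f_0$ fixed and $\delta$ small. By Lemma \ref{moments} we can give the hyperelliptic surface a weight inducing a multiple of $H$, so that the matrix $B_i$ of Lemma \ref{block} is $1/l_i$ times a unitary matrix. Varying this weight continuously produces the matrices $B_i(x)=e^xB_ie^{\bar x}$, where $x$ is any small Hermitian matrix. As $\delta\to0$, the full matrix of $\omega^{-1}$ in an orthonormal basis tends to $B_i(x)\oplus0$.

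The map $Ju=-l_iB_i\bar u$ is a quaternionic structure on $\CC^{2m_i}$. The eigenspace of $\widehat B_i$ for $1/l_i$ consists of the pairs $(u,\overline{Ju})$, and $\mathbf j$ acts on it as $J$. The derivative of $\widehat{B_i(x)}$ on this space is the form
$$
\frac2{l_i}\big(\langle xu,u\rangle+\langle xJu,Ju\rangle\big).
$$
Every $J$-invariant Hermitian form arises in this way. This includes the case $m_i=1$, where these forms are scalar. So the direct sum $A(x)$ of the $\widehat{B_i(x)}$, with independent parameters in the summands, satisfies the assumption of Lemma \ref{stable} at $1/l_1,\dots,1/l_r$.

Add $\alpha$ odd tori and enough even tori to make the total genus $\gamma$, and connect all the pieces by a tree of necks of strength zero. The form $\omega$ now has a kernel of dimension $\alpha$, so its rank is the largest possible for a skew form on $V$. Apply Theorem \ref{surgery} for fixed $\delta$ and multiply the resulting weights by $2\pi\tau$. Then $\sigma_{\dim V+1}\to\infty$ as $\tau\to0$, and the matrix of $\Omega$ on the first $\dim V$ eigensections tends to that of $\omega$. For small $\tau$ it has the same rank as $\omega$. Thus $h=\alpha$, and the generalized inverses converge as well.

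Choose $\delta\to0$ and $\tau\to0$, the latter sufficiently fast. The self-adjoint operators associated with these generalized inverses converge to $A(x)\oplus0$, uniformly in $x$. Lemma \ref{stable} yields metrics for which each $l_i$ has multiplicity $m_i$ while all other positive eigenvalues tend to infinity. The surface has genus $\gamma$ and parity $\alpha$, so it is spin diffeomorphic to $M$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounds on multiplicities and gaps}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We turn to the restrictions which hold for every metric.

\begin{prop}\label{mult}
If $M$ has a meromorphic function of degree $d\ge1$, then the multiplicity $m$ of $\lambda=\lambda_k$ is at most $d+h+2(k-1)$.
\end{prop}

\begin{proof}
After a M\"obius transformation the function, which we call $\phi$, has $d$ simple poles. The space $E=\ker(T^2+\lambda^2)$ has complex dimension $2m$ and carries the quaternionic structure $J=T/\lambda$. Let $E'$ consist of those $s\in E$ for which $s$ and $Js$ vanish at all poles of $\phi$. It is $J$-invariant and has complex dimension at least $2(m-d)$.

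For $s\in E'$ both $s$ and $\db s$ vanish at each pole, so $s=cz+O(|z|^2)$ there. Hence $\phi s$ is Lipschitz and $T(\phi s)=\lambda\bar\phi\,Js$. The Hermitian form
$$
q(s)=\|T(\phi s)\|^2-\lambda^2\|\phi s\|^2=\lambda^2\big(\|\phi Js\|^2-\|\phi s\|^2\big)
$$
on $E'$ satisfies $q(Js)=-q(s)$. Its positive and negative indices therefore agree, and $q\le0$ on a complex subspace of dimension at least $m-d$.

By \eqref{sigma} at most $h+2(k-1)$ of the $\sigma_j$ are smaller than $\lambda$. If $m-d$ exceeds this number, there is $s\ne0$ in $E'$ such that $q(s)\le0$ and $\phi s$ is orthogonal to the corresponding eigensections. The min-max principle then gives $\phi s\in E$. But away from the poles
$$
(T^2+\lambda^2)(\phi s)=2\lambda f^{-1}\phi'\,\overline{Js},
$$
which does not vanish identically. This is a contradiction.
\end{proof}

The second restriction says that large gaps can occur only at the bottom of the spectrum.

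\begin{prop}\label{gap}
For $k>\gamma$ there is a constant $C(\gamma,k)$ such that $\sigma_k\le C(\gamma,k)\,\sigma_{\gamma+1}$ on every closed connected Riemannian spin surface of genus $\gamma$.
\end{prop}

We begin with the local statement. Denote the singular values of a compact operator by $\varsigma_1\ge\varsigma_2\ge\cdots$.

\begin{lemma}\label{cauchy}
There is an absolute constant $c>0$ with the following property. Let $f\ge0$ be bounded with compact support in $\CC$, and put $\mu=f\,dA$ and $B=f^{1/2}\cC f^{1/2}$. Then $\varsigma_k(B)\ge ck^{-3}\|B\|$ for all $k$. Moreover, if a Borel set $Q$ lies in a disc of radius $r$, then
\begin{equation}\label{comm}
\|1_QB1_Q\|\ge\frac{\mu(Q)}{4\pi r}.
\end{equation}
\end{lemma}

\begin{proof}
Let $z_0$ be the centre of the disc. The commutator of $z-z_0$ with $1_QB1_Q$ has rank at most one and norm $\mu(Q)/2\pi$. This proves \eqref{comm}.

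Let $\vartheta$ be the supremum of $\mu(\Delta)/r$ over all discs $\Delta$, where $r$ is the radius. We may assume $\vartheta>0$. The lemma follows from the two inequalities
\begin{equation}\label{two}
\varsigma_k(B)\ge ck^{-2}\vartheta,\qquad \varsigma_k(B)\ge\|B\|-Ck\vartheta .
\end{equation}

For the first, translate, dilate and multiply $\mu$ by a constant so that the unit disc has mass $1$ and $\vartheta\le2$. Put $\rho=1/(32k^2)$. We choose successively sets $Q_1,\dots,Q_k$ of diameter at most $\rho$, of equal mass $a=c\rho^2$, and at mutual distance at least $1/(8k)$. This is possible because the $1/(8k)$-neighbourhoods of the sets already chosen have total mass at most $1/2$, and the rest of the unit disc is covered by $C\rho^{-2}$ sets of diameter $\rho$. Compress $B$ to the union of the $Q_j$. By \eqref{comm} each diagonal block has norm at least $8k^2a/\pi$. The off-diagonal part has Hilbert--Schmidt norm at most $4k^2a/\pi$. Hence $\varsigma_k(B)\ge4k^2a/\pi\ge ck^{-2}$.

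For the second, let $P_-,P_+$ be the two half-planes bounded by a vertical line. For $z\in P_-$ and $w\in P_+$, the kernel $1/(z-w)$ is a constant multiple of the reproducing kernel of the Hardy space of $P_-$, evaluated at $z$ and at the mirror image of $w$. By Carleson's embedding theorem \cite[Ch.~II]{garnett}, this Hardy space embeds with norm at most $C\vartheta^{1/2}$ in the $L^2$-space of any measure which gives mass at most $\vartheta r$ to discs of radius $r$. Applying this to $\mu$ and to its mirror image gives
$$
\|1_{P_\mp}B1_{P_\pm}\|\le C\vartheta .
$$
The norm of the compression of $B$ to a vertical strip depends continuously on the edges of the strip. So any strip can be cut into two strips with equal norms, and the norm drops by at most $C\vartheta$. After $k-1$ cuts we have $k$ diagonal blocks of norm at least $\|B\|-Ck\vartheta$, and their sum differs from $B$ by at most $Ck\vartheta$. This proves \eqref{two}.
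\end{proof}

We prove Proposition \ref{gap} by contradiction. Note that $\sigma_{\gamma+1}>0$, since $h\le\gamma$. Suppose that $\sigma_k/\sigma_{\gamma+1}\to\infty$ along a sequence of surfaces $M_n$ of genus $\gamma$.

We apply the Deligne--Mumford compactness theorem \cite[Ch.~IV]{hummel}, which is elementary for $\gamma\le1$, in the following form. After passing to a subsequence, $M_n$ has a conformal background metric for which it is the union of a fixed compact surface $K$, on which the background metrics converge smoothly, and a fixed number of flat cylinders of circumference $2\pi$ whose lengths tend to infinity. We let $K$ overlap each end of each cylinder in a piece of fixed large length. The limit is a surface with cylindrical ends, conformal to the smooth part of a connected nodal curve of arithmetic genus $\gamma$. We may assume that the spin structure is independent of $n$. On each cylinder, with coordinate $\zeta=x+iy$, the sections $s\sqrt{d\zeta}$ are either periodic or antiperiodic in $y$. From now on $n$ is large, it is dropped from the notation, and all constants are independent of it.

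Choose holomorphic charts $z_i$ onto $\{|z|<4\}$ with bounded overlap, in which the background metric is uniformly comparable to $|dz_i|^2$, and such that the sets $\{|z_i|<1\}$ cover $M$. Put $\Delta_i=\{|z_i|<2\}$ and $[u]_i=\int_{\Delta_i}|u|\,dA$. We partition the indices into \emph{cells}. All charts inside one periodic cylinder form one cell, and every other chart is a cell by itself. For a section $s$, and for $\nu$ of the same type as $\db s$, put
$$
\|s\|_*^2=\sum_{\text{cells }I}\max_{i\in I}\,[s]_i^2,\qquad
\|\nu\|_{**}^2=\sum_{\text{cells }I}\Big(\sum_{i\in I}[\nu]_i\Big)^2 .
$$
These norms do not involve the weight $f$.

\begin{lemma}\label{apriori}
There is a closed subspace $\cZ\subset H^1(S)$ of complex codimension at most $\gamma$ on which $\|s\|_*\le C\|\db s\|_{**}$.
\end{lemma}

\begin{proof}
On the infinite cylinder $2\db$ has the fundamental solution $\frac1{4\pi}\coth(\zeta/2)$ in the periodic case and $\frac1{4\pi\sinh(\zeta/2)}$ in the antiperiodic case. Both are locally integrable. Away from the pole the first is bounded and the second decays exponentially. Cut off $s$ near the ends of each cylinder and represent it as a convolution. Young's inequality then gives
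\begin{equation}\label{thick}
\|s\|_*\le C\big(\|\db s\|_{**}+\|s\|_{L^1(K)}\big).
\end{equation}

Let $V$ be the space of bounded holomorphic sections on the limit surface whose constant Fourier coefficients agree on the two ends coming from each periodic cylinder. For $s\in V$ the $1$-form $s^2$ has at most simple poles at the nodes, with opposite residues on the two branches. Such forms make up a space of dimension $\gamma$. A homogeneous quadratic map $\CC^{\gamma+1}\to\CC^\gamma$ has a non-trivial zero, while $s\mapsto s^2$ has none. Hence $\dim V\le\gamma$. Choose $\dim V$ functionals, given by integration against smooth sections over $K$, which separate the points of $V$. Let $\cZ$ be their common kernel on $M$.

If the estimate fails, then along a subsequence there are $s_n\in\cZ$ with $\|s_n\|_*=1$ and $\|\db s_n\|_{**}\to0$. In each chart $s_n$ differs from a holomorphic function by $o(1)$ in $L^1$. So a subsequence converges in $L^1_{\rm loc}$ to a bounded holomorphic section $s$ on the limit surface, and $s\ne0$ by \eqref{thick}. Along a periodic cylinder the mean of $s_n$ over a circle varies by at most $C\|\db s_n\|_{**}$. Thus $s\in V$. All the chosen functionals vanish on $s$, which is a contradiction.
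\end{proof}

Since $\db$ has index zero and is injective on $\cZ$, the equation $2\db s=\nu$ has a unique solution $s\in\cZ$ for all $\nu$ in a subspace of $L^2$ of codimension at most $\gamma$. We call such $\nu$ \emph{admissible}.

\begin{proof}[Proof of Proposition \ref{gap}]
Let $B_i$ be the operator $f^{1/2}\cC f^{1/2}$ on $L^2(\Delta_i)$, and put
$$
\cN=\max_i\|B_i\|,\qquad \cM=\max_I\sum_{i\in I}[f]_i .
$$
By \eqref{comm} and the Cauchy--Schwarz inequality,
\begin{equation}\label{basic}
[f]_i\le C\cN,\qquad \|\db s\|_{**}^2\le C\cM\|Ts\|^2 .
\end{equation}
We will compare both $1/\sigma_{\gamma+1}$ and $1/\sigma_k$ with $\cN+\cM$.

\emph{Step 1: $1/\sigma_{\gamma+1}\le C(\cN+\cM)$.}
Let $s\in\cZ$ and $\nu=2\db s$. The function $s-\cC(1_{\Delta_i}\nu)$ is holomorphic on $\Delta_i$, so it is bounded by $C([s]_i+[\nu]_i)$ on $\{|z_i|<1\}$. Therefore
$$
\int_{|z_i|<1}f|s|^2\,dA\le2\cN^2\int_{\Delta_i}f^{-1}|\nu|^2\,dA+C[f]_i\big([s]_i+[\nu]_i\big)^2 .
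$$
Summing over $i$ and using Lemma \ref{apriori} and \eqref{basic}, we get
$$
\|s\|^2\le C\cN^2\|Ts\|^2+C\cM\big(\|s\|_*^2+\|\nu\|_{**}^2\big)\le C(\cN+\cM)^2\|Ts\|^2 .
$$
The claim follows from the min-max principle.

\emph{Step 2: $1/\sigma_k\ge c\cN$.}
Choose $i$ with $\|B_i\|=\cN$ and let $j$ be a positive integer. By Lemma \ref{cauchy} there is a subspace of $L^2(\Delta_i)$ of dimension $k+\gamma+j$ on which
$$
\|B_iv\|\ge c(k+\gamma+j)^{-3}\cN\|v\| .
$$
Restrict to those $v$ for which $\nu=f^{1/2}v$ is admissible, and let $s\in\cZ$ be the solution. Then $\|Ts\|=\|v\|$. The function $u=s-\cC\nu$ is holomorphic for $|z_i|<4$. By Lemma \ref{apriori} it is bounded for $|z_i|<3$ by $C[\nu]_i\le C\cN^{1/2}\|v\|$. Require also that $u$ vanish to order $j$ at $z_i=0$. The Schwarz lemma improves the bound on $\Delta_i$ by the factor $(2/3)^j$. We are left with a space of sections of dimension at least $k$ on which
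$$
\|s\|\ge\big(c(k+\gamma+j)^{-3}-C(2/3)^j\big)\cN\|Ts\| .
$$
A large fixed $j$ gives the claim.

\emph{Step 3: $1/\sigma_k\ge c\cM$ if $\cM/\cN$ exceeds a suitable constant.}
In this case, by \eqref{basic}, $\cM$ is attained on a periodic cylinder. Put $p=k+\gamma$. Cut the cylinder along circles into consecutive pieces $Z_0,\dots,Z_{2p}$ of equal mass $a=\int_{Z_l}f\,dA$, so that $a\ge c\cM$. Consider admissible
$$
\nu=f\sum_{l=1}^pt_l1_{Z_{2l-1}},\qquad t\in\CC^p .
$$
The solutions $s\in\cZ$ form a space of dimension at least $k$, and $\|Ts\|^2=a|t|^2$. On $Z_{2l}$ the section $s$ is holomorphic, so its mean over a circle is a constant $s_l$. Integrating the equation gives $s_l-s_{l-1}=at_l/2\pi$, and hence $\sum|s_l|^2\ge ca^2|t|^2$.

Let $Z_{2l}'$ be the set of points of $Z_{2l}$ at distance $\varrho\ge1$ from its boundary. A piece of the cylinder of unit length has mass at most $C\cN$, so $Z'_{2l}$ has mass at least $a/2$. The Laurent expansion gives $|s-s_l|\le Ce^{-\varrho}\|s\|_*$ on $Z'_{2l}$. Therefore
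$$
\int_{Z'_{2l}}f|s-s_l|^2\,dA\le C\cN\|s\|_*^2\le C\cN\cM\|Ts\|^2 .
$$
It follows that $\|s\|\ge\big(c\cM-C(\cN\cM)^{1/2}\big)\|Ts\|$, which proves the claim.

Steps 2 and 3 give $1/\sigma_k\ge c(\cN+\cM)$ in all cases. Together with Step 1 this bounds $\sigma_k/\sigma_{\gamma+1}$ along the subsequence, contrary to our assumption.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorems}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proof}[Proof of Theorem \ref{main1}]
The first and third statements are cases of Proposition \ref{prescribe}. Suppose that $2m>\gamma-\alpha$. Since $\alpha\le h\le\gamma$, we have $\gamma+1\le h+2m\le\gamma+2m$. By \eqref{sigma} and Proposition \ref{gap},
$$
\lambda_{m+1}=\sigma_{h+2m+1}\le\sigma_{\gamma+2m+1}\le C\sigma_{\gamma+1}\le C\sigma_{h+2m}=C\lambda_m ,
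$$
where $C$ depends only on $\gamma$ and $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The first two statements are Propositions \ref{mult} and \ref{transplant}. Every closed Riemann surface of genus $\gamma$ has a non-constant meromorphic function of degree at most $(\gamma+3)/2$ \cite[Ch.~V]{acgh}. Together with $h\le(\gamma+1)/2$ this gives $\overline m_k(M)\le2k+\gamma$.

If $\gamma\le19k$, the lower bound follows from $\overline m_k(M)\ge k$. If $\gamma>19k$, put $m=\lfloor(\gamma-2k+1)/9\rfloor$, so that $2(k-1)+9m\le\gamma-\alpha$. Proposition \ref{prescribe} gives a metric with $k-1$ simple eigenvalues followed by one of multiplicity $m$, and $m\ge(\gamma-2k-7)/9\ge(k+\gamma)/20$.
\end{proof}

Our methods do not give the exact value of $\overline m_k(M)$ in general, nor an explicit constant in Proposition \ref{gap}. On the sphere the upper and lower bounds for the multiplicity differ by a factor of less than two, and we expect that the lower bound is the true value.

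\begin{conjecture}
For every metric on $S^2$ the multiplicity of $\lambda_k$ is at most $k$.
\end{conjecture}

The factor two is lost in the proof of Proposition \ref{mult}, which uses only half of the sections $\phi s$.

\end{document}
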